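\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\dbar}{\bar\partial}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Tr}{\operatorname{Tr}}

\title[The complex WKB problem]{The complex WKB problem on the background of the Hitchin system.}
\author{Claude}
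\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In this paper, we study the complex WKB problem for connections of arbitrary rank on a
compact Riemann surface. When the spectral curve is smooth, we prove that the parallel
transport has an asymptotic expansion to all orders. It is a finite sum of WKB symbols
of chains on the spectral curve, with coefficients that depend only on this curve. For
a generic spectral curve it follows that the WKB exponents exist as limits and are
determined by the curve, as predicted by Katzarkov, Noll, Pandit and Simpson. We also
show that the growth rate of any regular function on the character variety is locally
a maximum of finitely many real periods. The proof treats the semiclassical limit
on the background of the Hitchin system and does not use Stokes curves.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

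Linear differential equations with a small parameter in front of the derivative are
among the oldest objects of semiclassical analysis. On a compact Riemann surface $C$
the basic example is the family of flat connections $\nabla_0-\hbar^{-1}\phi$, where
$\phi$ is a Higgs field. The \textbf{complex WKB problem} asks how its parallel
transport $T_{PQ}(\hbar)$ between two points of the universal cover behaves as
$\hbar\to0$. The answer is expected to involve only integrals over the spectral curve
$\Sigma\subset T^*C$ of $\phi$. Formal solutions are easy to write down away from the
branch points. The difficulty is to show that they describe a true solution after it
has been continued along a long path.

In rank two this is the subject of exact WKB analysis, see \cite{Voros, IN, Nik}. In
higher rank Stokes curves cross and create new ones \cite{BNRo, HKT}. Gaiotto, Moore
and Neitzke organized these curves into spectral networks and predicted the asymptotic
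of the holonomy \cite{GMN}. The closest rigorous results that we know are the following.
Simpson obtained asymptotic expansions when $\phi$ is diagonal \cite{S91}. For a generic
Higgs field he continued the Laplace transform of the monodromy analytically and
deduced that its upper growth rate is described by a polygon \cite{S04}. He pointed out
that this method gives no asymptotic expansion. Katzarkov, Noll, Pandit and Simpson
showed that limits of $\hbar\log\|\wedge^kT_{PQ}\|$ along an ultrafilter come from a
harmonic map to a building, and computed them along noncritical paths \cite{KNPS1}.
Their conjectures predict that for generic $\phi$ these \textbf{WKB exponents} are
determined by $\Sigma$ alone \cite{KNPS1, KNPS2}. Related results for Stokes matrices at
degenerate values of the parameters are in \cite{Xu, ANXZ}.

In this paper, we obtain the asymptotic expansion in any rank and for every smooth
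spectral curve. Theorem \ref{th:transport} says that for $P,Q$ away from the branch points
\[
    \wedge^kT_{PQ}(\hbar)=\sum_{\Gamma\in\cS}c_\Gamma\,\cX_\Gamma(\hbar)
        +O(\hbar^re^{\nu/\hbar})\qquad\text{for every } r.
\]
Here $\cS$ is a finite nonempty set of chains on $\Sigma$ with the same real action
$\nu$, and $\cX_\Gamma$ is the WKB series of $\Gamma$. The set $\cS$ and the constants
$c_\Gamma\ne0$ are the same for all families with the spectral curve $\Sigma$. Theorem
\ref{th:exponents} deduces the prediction about WKB exponents. Theorem \ref{th:traces}
gives the corresponding expansion for traces of the monodromy.

The method resembles the work of Liashyk, Reshetikhin and Sechin on \textbf{hybrid
systems} \cite{LRS}, whose terminology we borrow. There the leading part of a semiclassical family is a classical
integrable system, and the terms of first order in $\hbar$ are kept as a flat connection
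along its invariant Lagrangian submanifolds. A similar splitting appears here twice. First, the
hybrid limit of a family of connections is the Lagrangian curve $\Sigma$ with a flat
line bundle on it. Second, we let this limit vary over the Hitchin system. The classical
actions and the holonomies of the line bundle then become coordinates on the space of
flat connections. In these coordinates the Cauchy--Riemann equations are a multi-time
evolution along the actions, whose commuting Hamiltonians have integer spectrum. This is
why only periods occur as growth rates.

Several ingredients are known. Formal diagonalization is classical \cite{Wasow}, and its
use for the formal neighborhood of a Hitchin fiber goes back to Arinkin \cite{Ar}. The
expectation that the space of flat connections looks like a complex torus near such a
fiber is due to \cite{GMN, KS}. Correcting almost holomorphic sections by $L^2$
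estimates is a standard device \cite{Hor, Dem, Tian}. The new step is to apply it on a
whole cone at infinity. This gives one holomorphic chart that serves all small $\hbar$.

Our proof gives no rule for finding $\cS$ and $c_\Gamma$. We do not prove Borel
summability, and we do not construct the universal building of \cite{KNPS1}. Singular
spectral curves, connections with poles, and the version of the problem for harmonic
bundles \cite{Moch} are not treated.

The paper is organized as follows.

In section \ref{sec:symbols} we recall the moduli space of $\hbar$-connections, define
WKB symbols, and describe the hybrid limit.

In section \ref{sec:coordinates} we show that the symbols give almost holomorphic
coordinates near a Liouville torus of the Hitchin system.

In section \ref{sec:evolution} we correct these coordinates and expand holomorphic
functions of exponential growth. The $L^2$ estimate is proved in appendix \ref{sec:appendix}.

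The asymptotic of the parallel transport is derived in section \ref{sec:transport}, and
that of the monodromy in section \ref{sec:traces}.

We end with two conventions. In asymptotic formulas $\hbar$ tends to zero through
positive values. Norms are taken with respect to Hermitian metrics that depend smoothly
on all parameters, including at $\hbar=0$. The results do not depend on this choice.

\section{Connections with a small parameter}\label{sec:symbols}

\subsection{The moduli space and the Hitchin system}

Let $C$ be a compact Riemann surface of genus $g\ge2$ and $\widetilde C$ its universal
cover. We consider holomorphic vector bundles $E$ of rank $n\ge2$ and degree zero. An
\textbf{$\hbar$-connection} is a $\CC$-linear map of sheaves
$\nabla\colon E\to E\otimes K_C$ such that
\[
    \nabla(fs)=f\,\nabla s+\hbar\,s\otimes df.
\]
Locally $\nabla=\hbar\,d-A$. For $\hbar=0$ the map $\phi=-\nabla$ is a Higgs field. For
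$\hbar\neq0$ the operator $\hbar^{-1}\nabla$ is a flat connection. We denote its
monodromy by $\rho$, and its parallel transport between $P,Q\in\widetilde C$ by
$T_{PQ}\colon E_P\to E_Q$.

We will use the following known facts.

\begin{enumerate}
\item Stable $\hbar$-connections, with $\hbar\in\CC$ varying, form a complex manifold
$\cM$, and $\hbar\colon\cM\to\CC$ is a submersion \cite{S97}. Its fibers are denoted by
$\cM_\hbar$. Universal families exist locally, and their automorphisms are scalar. The
\textbf{scaling} $(E,\nabla)\mapsto(E,t\nabla)$, $t\in\CC^*$, multiplies $\hbar$ by $t$
and does not change $T_{PQ}$.

\item The character variety $\mathcal R=\Hom(\pi_1C,GL_n)/\!/GL_n$ is irreducible, and
the monodromy identifies $\cM_1$ analytically with an open subset of $\mathcal R$
\cite{S94}. Regular functions on $\mathcal R$ are polynomials in the traces
$\Tr\rho(\gamma)$ \cite{Pro}.

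\item The characteristic polynomial of $\phi$ defines the Hitchin map
$\cM_0\to B=\bigoplus_{j=1}^nH^0(C,K_C^j)$ \cite{Hit, BNRa}. Let $B^{sm}\subset B$ be
the set where the spectral curve $\pi\colon\Sigma_b\to C$ is smooth. Such a curve is
connected. Higgs bundles over $B^{sm}$ are stable, and there the Hitchin map is a proper
submersion. The eigenline bundle $L\subset\pi^*E$ identifies the fiber $\cJ_b$ with a
component of $\mathrm{Pic}(\Sigma_b)$. If $\lambda$ is the Liouville form of $T^*C$,
the derivative of its class $[\lambda]\in H^1(\Sigma_b,\CC)$ is an isomorphism
$T_bB\to H^0(\Sigma_b,K_{\Sigma_b})$.
\end{enumerate}

The fibers $\cJ_b$ are the Liouville tori of the Hitchin system. We write
$d=\operatorname{rk}H_1(\Sigma_b,\ZZ)$, which is also the complex dimension of
$\cM_\hbar$. On a compact subset of $\cM$, Gronwall's inequality gives
\begin{equation}\label{eq:gronwall}
    \log\|T_{PQ}\|\le\mathrm{const}\cdot\operatorname{dist}(P,Q)/|\hbar|.
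\end{equation}

\begin{definition}
A \textbf{semiclassical family} over $b\in B^{sm}$ is a holomorphic family
$(E_\hbar,\nabla_\hbar)$ of $\hbar$-connections, defined for small $\hbar$, whose value
at $\hbar=0$ lies in $\cJ_b$.
\end{definition}

The family $\hbar\nabla_0-\phi$ on a fixed bundle is an example.

\subsection{WKB symbols}\label{sec:wkb-symbols}

Fix $b\in B^{sm}$. Let $C^\circ$ be the complement of small closed discs around the
branch points, and let $\Sigma^\circ\subset\Sigma_b$ be its preimage. For nearby spectral
curves, the covering of $C^\circ$ is canonically identified with $\Sigma^\circ$.

Consider a holomorphic family of $\hbar$-connections over a manifold on which $\hbar$ is
a submersion. Assume that its spectral curves at $\hbar=0$ are close to $\Sigma_b$. The
two cases we need are semiclassical families and open subsets of $\cM$.

\begin{lemma}\label{lem:formal}
For every $N$, each local eigenline bundle over $C^\circ$ has a unique extension to a
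$\nabla$-invariant line subbundle of $E$ modulo $\hbar^{N+1}$.
\end{lemma}

\begin{proof}
Suppose that $L$ is invariant modulo $\hbar^j$, $j\ge1$, and lift it locally to a
subbundle modulo $\hbar^{j+1}$. The map $L\to(E/L)\otimes K_C$ induced by $\nabla$ is
linear over functions and has the form $\hbar^j\sigma$. Changing the lift by
$\hbar^j\tau$, with $\tau\in\Hom(L,E/L)$, changes $\sigma$ by $-(\phi-\lambda)\tau$.
Since $\phi-\lambda$ is invertible on $E/L$, exactly one lift is invariant.
\end{proof}

Thus, modulo $\hbar^{N+1}$, the bundle $E$ splits locally over $C^\circ$ into invariant
lines, and these form a line bundle on $\Sigma^\circ$. Let $\gamma$ be a path in
$\Sigma^\circ$ from $p$ to $q$. Choose a generator $\psi$ of this line bundle along
$\gamma$. Let $\psi^*$ be the covector that equals $1$ on $\psi$ and vanishes on the
other lines. Then $\nabla\psi=-\alpha\psi$, where $\alpha$ is a one-form equal to
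$\lambda$ modulo $\hbar$. The \textbf{WKB symbol} of $\gamma$ is
\begin{equation}\label{eq:symbol}
    \cX_\gamma=\exp\Big(\frac1\hbar\int_\gamma\alpha\Big)\,\psi(q)\otimes\psi^*(p)
        \in\Hom(E_{\pi(p)},E_{\pi(q)}).
\end{equation}
If $\gamma$ is closed, we also have the scalar symbol
\begin{equation}\label{eq:closed-symbol}
    X_\gamma=e^{W_\gamma/\hbar},\qquad
    W_\gamma=\int_\gamma\alpha+\hbar\log\langle\psi^*(p),\psi(q)\rangle .
\end{equation}
The data in these formulas are defined modulo $\hbar^{N+1}$. Replacing them locally by
holomorphic lifts, we obtain a \textbf{representative of order $N$}. A change
$\psi\mapsto u\psi$ replaces $\alpha$ by $\alpha-\hbar\,d\log u$. Therefore two
representatives of $W_\gamma$ differ by an element of $2\pi i\hbar\ZZ$ plus $\hbar^{N+1}$
times a holomorphic function. Two representatives of $\cX_\gamma$ differ by $\hbar^N$
times the exponential in \eqref{eq:symbol} times a holomorphic section.

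Fix closed paths $\gamma_1,\dots,\gamma_d$ in $\Sigma^\circ$ that form a basis of
$H_1(\Sigma_b,\ZZ)$. Write $X_j=X_{\gamma_j}$, and $X^m=\prod_jX_j^{m_j}$ for $m\in\ZZ^d$.

Now let $P,Q\in\widetilde C$ lie over $C^\circ$, and let $1\le k\le n$. The index $a$
will run over pairs consisting of a $k$-element subset of the fiber of $\Sigma^\circ$
over $P$ and a $k$-element subset of the fiber over $Q$. For each $a$ fix $k$ paths in
$\Sigma^\circ$ that join the first subset to the second. Let $\delta_a$ be their sum and
$\cX_a\in\Hom(\wedge^kE_P,\wedge^kE_Q)$ the exterior product of their symbols. A
\textbf{class} is a pair $\Gamma=(a,m)$, regarded as the chain
$\delta_a+\sum_jm_j\gamma_j$. Its symbol and its action are
\[
    \cX_\Gamma=X^m\cX_a,\qquad Z_\Gamma=\int_\Gamma\lambda .
\]
Every chain with the same boundary as $\delta_a$ is homologous in $\Sigma_b$ to exactly
one class $(a,m)$.

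\subsection{The hybrid limit}

For a semiclassical family, the operator $\nabla+\lambda$ on the line bundle of lemma
\ref{lem:formal} is divisible by $\hbar$. The quotient at $\hbar=0$ is a connection $D$
on $L|_{\Sigma^\circ}$. We call $(\Sigma_b,L,D)$ the \textbf{hybrid limit} of the family.
By \eqref{eq:closed-symbol},
\begin{equation}\label{eq:first-order}
    W_{\gamma_j}=\oint_{\gamma_j}\lambda+\hbar\mu_j+O(\hbar^2),
\end{equation}
where $e^{\mu_j}$ is the holonomy of $D$ along $\gamma_j$.

\begin{lemma}\label{lem:residue}
The connection $D$ extends to a connection on $L$ over $\Sigma_b$ with logarithmic poles.
Its residue at a point of ramification index $e$ is $(e-1)/2$.
\end{lemma}

\begin{proof}
Trivialize the family over a disc in $C$, so that $\nabla=\hbar\,d-\phi-\hbar A_1$ modulo
$\hbar^2$. Let $\psi_0$ generate $L$, and let $\psi_0^\vee$ be a left eigenvector with the
same eigenvalue. Pairing $(\nabla+\lambda)(\psi_0+\hbar\psi_1)$ with $\psi_0^\vee$ gives
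\[
    D\psi_0=\frac{\langle\psi_0^\vee,(d-A_1)\psi_0\rangle}
        {\langle\psi_0^\vee,\psi_0\rangle}\,\psi_0 .
\]
Choose local coordinates in which $\pi$ is $z=t^e$. Since $E_0$ is the direct image of a
line bundle on $\Sigma_b$, it has a local summand with the basis $t^{e-1},\dots,t,1$, on
which $\phi$ is multiplication by $\lambda$. In this basis we can take
\[
    \psi_0=(1,t,\dots,t^{e-1}),\qquad\psi_0^\vee=(t^{e-1},\dots,t,1).
\]
Then $\langle\psi_0^\vee,\psi_0\rangle=e\,t^{e-1}$ and
$\langle\psi_0^\vee,d\psi_0\rangle=\frac12e(e-1)t^{e-2}dt$. The form $A_1$ is pulled back
from $C$, so it is divisible by $t^{e-1}$. The lemma follows.
\end{proof}

Note that the residues do not depend on the family. Hence for two families over $b$ the
bundle $L\otimes L'^{-1}$ carries a holomorphic connection on all of $\Sigma_b$.

\section{Hybrid coordinates near a Liouville torus}\label{sec:coordinates}

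\subsection{Gluing the symbols}

Let $Z\in\CC^d$ be the vector of periods of $\lambda$ over $\gamma_1,\dots,\gamma_d$. A
holomorphic one-form on $\Sigma_b$ is determined by the real parts of its periods, and
these are arbitrary. By fact (3), $\re Z$ is a system of real coordinates on $B$ near
$b$. Put $Y_0=\re Z(b)$. This vector is nonzero because $\lambda\ne0$ on $\Sigma_b$.

Below, a \textbf{cone} means an open convex cone in $\RR^d$ that contains $Y_0$. Periods
are homogeneous of degree one under the scaling. So on a small cone there are smooth
functions $H$ and $\sigma_a$, homogeneous of degree one, such that
\[
    \im Z=H(\re Z),\qquad\re\int_{\delta_a}\lambda=\sigma_a(\re Z).
\]

Choose a thin real hypersurface $S\subset\cM$ that contains $\cJ_b$ and is transversal to
the orbits of $\RR_{>0}$. The scaling gives a local diffeomorphism
$\cN=\RR_{>0}\times S\to\cM$, and we pull back all structures to $\cN$.\footnote{We do
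not need this map to be injective. It is injective near $\cJ_b$.} In particular, $\cN$
carries the scaling-equivariant holomorphic bundle $\cH=\Hom(\wedge^kE_P,\wedge^kE_Q)$.
We give $\cH$ a scaling-invariant metric.

Fix $N\ge1$. After shrinking $S$, cover $\cN$ by finitely many $\RR_{>0}$-invariant open
sets with representatives $W^{(i)}=(W^{(i)}_{\gamma_j})_j$ and $\cX_a^{(i)}$ of order $N$.
We take $W^{(i)}$ homogeneous of degree one and $\cX^{(i)}_a$ invariant. For this, choose
them on a local holomorphic slice and extend them by the scaling. Let $\chi_i$ be an
invariant partition of unity, and put
\begin{equation}\label{eq:gluing}
    W=\sum_i\chi_iW^{(i)},\qquad e_a=\sum_i\chi_i\cX_a^{(i)}.
\end{equation}
In the first sum the branches are chosen so that $W^{(i)}-W^{(l)}$ is divisible by
$\hbar^{N+1}$. Then $W$ is smooth and is defined modulo $2\pi i\hbar\ZZ^d$.

\subsection{Actions and angles}

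From now on $\hbar\ge0$ is real. Let $\TT=(\RR/2\pi\ZZ)^d$, and define
\[
    Y=\re W\in\RR^d,\qquad\Theta=\frac{\im W-H(Y)}{\hbar}\in\TT .
\]
At $\hbar=0$ we have $W=Z$, so the numerator vanishes there. Thus $\Theta$ is smooth up
to $\hbar=0$. It is invariant under the scaling, while $\hbar$ and $Y$ have degree one.

\begin{proposition}\label{prop:coordinates}
There are a cone $V$ and $R>0$ such that $(\hbar,Y,\Theta)$ is a diffeomorphism from an
invariant neighborhood of $\cJ_b$ in $\cN\cap\{\hbar\ge0\}$ onto
\[
    \{(\hbar,Y)\mid Y\in V,\ 0\le\hbar<|Y|/R\}\times\TT .
\]
\end{proposition}

\begin{proof}
Along $\cJ_b$ the map $(\hbar,Y)$ is a submersion, and the kernel of its differential is
$T\cJ_b$. Let us compute $\Theta$ on $\cJ_b$. Every point of $\cJ_b$ is the center of a
semiclassical family. Along it, \eqref{eq:first-order} gives
\[
    \Theta|_{\hbar=0}=\im\mu-dH_{Y_0}(\re\mu).
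\]
The real linear map $\mu\mapsto\im\mu-dH_{Y_0}(\re\mu)$ sends $iu$ to $u$ for $u\in\RR^d$.
Its kernel is the image of $dZ$, which is $H^0(\Sigma_b,K_{\Sigma_b})$. So it induces a
diffeomorphism
\[
    \CC^d\big/\big(H^0(\Sigma_b,K_{\Sigma_b})+2\pi i\ZZ^d\big)\to\TT .
\]
The group on the left is $\mathrm{Pic}^0(\Sigma_b)$: the class of $\mu$ corresponds to the
line bundle that has a holomorphic connection with holonomy $e^\mu$. By lemma
\ref{lem:residue}, for two points of $\cJ_b$ the difference $\mu-\mu'$ represents
$L\otimes L'^{-1}$. By fact (3), $\Theta\colon\cJ_b\to\TT$ is therefore a diffeomorphism.

It follows that $(\hbar,Y,\Theta)$ is a local diffeomorphism along the compact set
$\cJ_b$ and is injective on it. Hence it maps a neighborhood of $\cJ_b$ diffeomorphically
onto a neighborhood of $\{(0,Y_0)\}\times\TT$. The scaling gives the statement.
\end{proof}

Let $\cD$ be the level set $\hbar=1$ in this neighborhood. It is a complex manifold, and
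the map $\cD\to\cM_1$ is locally biholomorphic. We identify any point with $\hbar>0$ with
its rescaling in $\cD$. The functions
\[
    w=W/\hbar=y+i\theta,\qquad y=Y/\hbar,\qquad\theta=\Theta+H(y)
\]
are invariant. They give a diffeomorphism
\[
    \cD\simeq\{y\in V\mid|y|>R\}\times\TT .
\]
We call $w$ the \textbf{hybrid coordinates}, and on $\cD$ we write $X_j=e^{w_j}$. Norms
and derivatives of forms on $\cD$ will refer to the flat metric $|dw|^2$.

\subsection{The complex structure}

\begin{proposition}\label{prop:almost}
After shrinking $V$ and increasing $R$, the following holds on $\cD$.
\begin{enumerate}
\item $\dbar w_j=O(|y|^{-N})$, together with all derivatives.
\item The sections $\hat e_a=e^{-\sigma_a(y)}e_a$ form a frame of $\cH$. Their Gram matrix
and its inverse are bounded.
\item $\dbar e_a=e^{\sigma_a(y)}\sum_{a'}\beta_{aa'}\hat e_{a'}$, where the forms
$\beta_{aa'}$ and their derivatives up to order three are $O(|y|^{3-N})$.
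\end{enumerate}
\end{proposition}

\begin{proof}
Rescale a point of $\cD$ so that $|Y|=1$ and $\hbar=1/|y|$. After shrinking, it then lies
in a fixed compact part of the domain of proposition \ref{prop:coordinates}. On the level
sets of $\hbar$ we have
\[
    \frac{\partial}{\partial\theta_j}=\frac{\partial}{\partial\Theta_j},\qquad
    \frac{\partial}{\partial y_j}=\hbar\frac{\partial}{\partial Y_j}
        -\sum_l\frac{\partial H_l}{\partial Y_j}\frac{\partial}{\partial\Theta_l}.
\]
These vector fields are smooth up to $\hbar=0$. So any function or form that is smooth on
$\cN$ is bounded in the flat metric, together with all its derivatives.

Fix one local representative $W^{(l)}$. By \eqref{eq:gluing},
\[
    \dbar w=\hbar^{-1}\sum_i\dbar\chi_i\,(W^{(i)}-W^{(l)}).
\]
This is $\hbar^N$ times a smooth form, which proves (1).

The exponent of $\cX_a^{(l)}$ has real part $\sigma_a(Y)/\hbar+O(1)=\sigma_a(y)+O(1)$.
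The remaining factors of the $\cX^{(l)}_a$ form a holomorphic frame of $\cH$ near
$\hbar=0$, because $E_P$ and $E_Q$ are the direct sums of their eigenlines. This proves (2).

Finally, $\dbar e_a=\sum_i\dbar\chi_i\,(\cX_a^{(i)}-\cX_a^{(l)})$ is $\hbar^N$ times the
exponential factor of $\cX_a^{(l)}$ times a smooth form. Thus $\beta_{aa'}=O(\hbar^N)$.
Each differentiation of an exponential factor costs at most one power of $\hbar$. This
proves (3).
\end{proof}

\section{The multi-time evolution along the actions}\label{sec:evolution}

\subsection{Holomorphic corrections}

Let $e^a$ be the frame of $\cH^*$ dual to $e_a$. Let $y^\perp$ be the component of $y$
orthogonal to $Y_0$, and put
\[
    q(y)=\frac{|y^\perp|^2}{\langle y,Y_0\rangle}.
\]

\begin{lemma}\label{lem:correction}
Let $r\ge1$ and $N\ge(r+1)d+5$. There are a cone $V'\subset V$ and constants $R',\kappa$
such that on $\cD'=\{y\in V',\ |y|>R'\}\subset\cD$ the following holds.
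\begin{enumerate}
\item There are smooth functions $v_j$ such that $\tilde w_j=w_j-v_j$ is holomorphic and
$|v_j|+|dv_j|=O(|y|^{-r})$.
\item There are holomorphic sections $\tilde e^{\,a}$ of $\cH^*$ such that
\[
    \|\tilde e^{\,a}-e^a\|=O\big(|y|^{-r}e^{-\sigma_a(y)+\kappa q(y)}\big).
\]
\end{enumerate}
\end{lemma}

The proof is in appendix \ref{sec:appendix}.

Write $\tilde w=\tilde y+i\tilde\theta$ and $\tilde X_j=e^{\tilde w_j}$. Take $y_*\in V'$
so large that $|v|<1/2$ and $|dv|<1/2$ over $y_*+V'$, and that the unit ball around $y_*$
lies in $V'$. On the convex set $(y_*+V')+i\RR^d$ the map $w\mapsto w-v$ is injective, and
it commutes with translations by $2\pi i\ZZ^d$. By the contraction principle, its image
contains $(2y_*+V')+i\RR^d$. Thus $\tilde X$ identifies an open part of $\cD'$
biholomorphically with the Reinhardt domain
\begin{equation}\label{eq:reinhardt}
    \{\tilde X\in(\CC^*)^d\mid\log|\tilde X|\in2y_*+V'\}.
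\end{equation}

\subsection{Functions of exponential growth}

In these coordinates a holomorphic function $F$ satisfies
\[
    \frac{\partial F}{\partial\tilde y_j}=\hat m_jF,\qquad
    \hat m_j=-i\frac{\partial}{\partial\tilde\theta_j},\qquad j=1,\dots,d.
\]
This is a multi-time evolution in $L^2(\TT)$ whose times are the actions. The Hamiltonians
$\hat m_j$ commute and have the joint spectrum $\ZZ^d$. The expansion in their
eigenvectors is the Laurent series
\begin{equation}\label{eq:laurent}
    F=\sum_{m\in\ZZ^d}c_m\tilde X^m,
\end{equation}
which converges absolutely on \eqref{eq:reinhardt}.

\begin{proposition}\label{prop:laurent}
Let $F$ be holomorphic on $\cD'$ and $\log|F|\le\mathrm{const}\cdot|y|$. There are a cone
$V''\subset V'$ and constants $c,\delta>0$ such that
\begin{equation}\label{eq:support}
    \langle m,y\rangle\le(c-\delta|m|)\,|y|
        \qquad\text{whenever } c_m\ne0 \text{ and } y\in V''.
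\end{equation}
For every $M$, the sum of the terms of \eqref{eq:laurent} with $|m|>M$ is
$O(e^{(c-\delta M)|y|})$ as $y\to\infty$ in $V''$.
\end{proposition}

\begin{proof}
Cauchy's inequality gives
$|c_m|e^{\langle m,\tilde y\rangle}\le\mathrm{const}\cdot e^{c_1|\tilde y|}$ on
$2y_*+V'$. Let $\tilde y$ tend to infinity along a ray. If $c_m\neq0$, we get
$\langle m,z\rangle\le c_1|z|$ for all $z\in V'$.

Choose a cone $V_1$ and $\delta>0$ such that $V'$ contains the closed ball of radius
$\delta|y|$ around each $y\in V_1$. For $m\ne0$ take $z=y+\delta|y|\,m/|m|$. This gives
\eqref{eq:support} on $V_1$ with $c=(1+\delta)c_1$.

Let $V''$ be a cone whose closure lies in $V_1\cup\{0\}$, and fix $y^\circ\in2y_*+V'$. For
large $y\in V''$ the vector $z=\tilde y-y^\circ$ lies in $V_1$, and $|z|=|y|+O(1)$. Therefore
\[
    \sum_{|m|>M}|c_m|e^{\langle m,\tilde y\rangle}
        \le e^{(c-\delta M)|z|}\sum_m|c_m|e^{\langle m,y^\circ\rangle}.
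\]
The last sum is finite.
\end{proof}

Note that by \eqref{eq:support}, for each $y\in V''$ only finitely many terms have
$\langle m,y\rangle$ above any given level.

\section{The semiclassical asymptotic of the parallel transport}\label{sec:transport}

\subsection{The asymptotic expansion}

Let $[PQ]$ be the projection to $C$ of a path from $P$ to $Q$ in $\widetilde C$.

\begin{theorem}\label{th:transport}
Let $b\in B^{sm}$ and $1\le k\le n$. Let $P,Q\in\widetilde C$ not lie over branch points,
and fix paths as in section \ref{sec:wkb-symbols}. There are a number $\nu\in\RR$, a finite
nonempty set $\cS$ of classes, and constants $c_\Gamma\in\CC^*$ for $\Gamma\in\cS$, with
the following properties.
\begin{enumerate}
\item For $\Gamma\in\cS$ we have $\re Z_\Gamma=\nu$, and $\pi_*\Gamma$ is homologous to $k[PQ]$.
\item For every semiclassical family over $b$ and every $r\ge1$,
\begin{equation}\label{eq:main}
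    \wedge^kT_{PQ}(\hbar)=\sum_{\Gamma\in\cS}c_\Gamma\,\cX_\Gamma(\hbar)
        +O(\hbar^re^{\nu/\hbar}),
\end{equation}
where the symbols of the family are represented to any order at least $r$.
\end{enumerate}
\end{theorem}

\begin{proof}
Fix $r$ and take $N$ as in lemma \ref{lem:correction}. The transport $s=\wedge^kT_{PQ}$
is a holomorphic section of $\cH$ over $\cD$ without zeros. The functions
\[
    F_a=\langle\tilde e^{\,a},s\rangle
\]
are holomorphic on $\cD'$. By \eqref{eq:gronwall} and lemma \ref{lem:correction} they have
at most exponential growth in $|y|$. So proposition \ref{prop:laurent} applies to their
expansions $F_a=\sum_mc_{(a,m)}\tilde X^m$.

Consider points of $\cD$ with
\begin{equation}\label{eq:strip}
    y=Y_0/\hbar+O(1),\qquad\theta\in\TT\text{ arbitrary}.
\end{equation}
At such points $q(y)$ is bounded and $\sigma_a(y)=\sigma_a(Y_0)/\hbar+O(1)$. By lemma
\ref{lem:correction} and proposition \ref{prop:almost}(2),
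\begin{equation}\label{eq:reconstruct}
    s=\sum_aF_a\,e_a+O(\hbar^r)\|s\| .
\end{equation}
In particular, the $F_a$ are not all zero. For $\Gamma=(a,m)$ we have
$\re Z_\Gamma=\sigma_a(Y_0)+\langle m,Y_0\rangle$. Define
\[
    \nu=\max\{\re Z_\Gamma\mid c_\Gamma\ne0\},\qquad
    \cS=\{\Gamma\mid c_\Gamma\neq0,\ \re Z_\Gamma=\nu\}.
\]
By proposition \ref{prop:laurent}, the maximum exists and $\cS$ is finite. The terms
outside $\cS$ contribute $O(e^{(\nu-\eta)/\hbar})$ to \eqref{eq:reconstruct}, for some
$\eta>0$. Hence $\|s\|=O(e^{\nu/\hbar})$. Since $\tilde X^m=X^m(1+O(\hbar^r))$, we obtain
\begin{equation}\label{eq:uniform}
    s=\sum_{(a,m)\in\cS}c_{(a,m)}X^me_a+O(\hbar^re^{\nu/\hbar})
\end{equation}
uniformly on \eqref{eq:strip}.

Along a semiclassical family over $b$ we have $Y=Y_0+O(\hbar)$, so \eqref{eq:strip} holds.
By the uniqueness in lemma \ref{lem:formal}, the restriction of $X^me_a$ to the family
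agrees with its symbol $\cX_{(a,m)}$ up to a relative error $O(\hbar^N)$. This proves
\eqref{eq:main} for the chosen $r$.

Let us show that the data do not depend on $r$ or on the choices made in the gluing. On the
torus $y=Y_0/\hbar$, a class with $\re Z_\Gamma=\nu$ satisfies
\[
    X^me_a=e^{\nu/\hbar}e^{i\langle m,\theta\rangle}\hat e_a .
\]
By Parseval's identity and proposition \ref{prop:almost}(2), for a finite set of such classes
\begin{equation}\label{eq:parseval}
    \int_\TT\Big\|\sum_\Gamma d_\Gamma X^me_a\Big\|^2d\theta
        \asymp e^{2\nu/\hbar}\sum_\Gamma|d_\Gamma|^2 .
\end{equation}
Two choices of the gluing give functions $X_j$ and sections $e_a$ that agree up to a
relative error $O(\hbar)$. So both versions of \eqref{eq:uniform} hold on this torus.
Comparing them by \eqref{eq:parseval}, we see that they have the same $\nu$, $\cS$ and
$c_\Gamma$.

It remains to find $\pi_*\Gamma$. Let $\xi$ be a unitary flat line bundle on $C$. Tensoring
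with $\xi$ preserves $\hbar$, $\cJ_b$ and the condition \eqref{eq:strip}. Identify $\xi_P$
with $\xi_Q$ by the transport along $[PQ]$. Then $s$ does not change. Up to a relative
error $O(\hbar)$, the symbol of $\Gamma$ is multiplied by the holonomy of $\xi$ along the
cycle $\pi_*\Gamma-k[PQ]$. By \eqref{eq:uniform} and \eqref{eq:parseval}, this holonomy is
$1$ for $\Gamma\in\cS$. Since $\xi$ is arbitrary, the cycle is homologous to zero.
\end{proof}

\begin{remark}
Replacing $\hbar$ by $e^{i\vartheta}\hbar$ amounts to rescaling $b$ by $e^{-i\vartheta}$.
So theorem \ref{th:transport} gives an expansion along every ray in the $\hbar$-plane, with
data depending on the ray. The error is measured against the largest exponential, so
exponentially smaller matrix entries are not resolved.
\end{remark}

\subsection{WKB exponents}

Terms of \eqref{eq:main} with the same boundary can interfere. The following condition
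excludes this.

\begin{definition}
A point $b\in B^{sm}$ is \textbf{non-resonant} if $\re\oint_\Gamma\lambda\ne0$ for every
nonzero $\Gamma\in H_1(\Sigma_b,\ZZ)$ with $\pi_*\Gamma=0$.
\end{definition}

The real periods are local coordinates on $B^{sm}$. Hence the resonant points form a
countable union of real hypersurfaces. Adding a scalar one-form to $\phi$ does not change
the periods in this definition. So almost every traceless $b$ is non-resonant as well.

\begin{theorem}\label{th:exponents}
Let $b\in B^{sm}$ be non-resonant. For all $P,Q\in\widetilde C$ and $1\le k\le n$, the limit
\[
    \nu^k_{PQ}(b)=\lim_{\hbar\to0}\hbar\log\|\wedge^kT_{PQ}(\hbar)\|
\]
exists and is the same for all semiclassical families over $b$. If $P,Q$ do not lie over
branch points, it is the real part of the action of a class, and
$\|\wedge^kT_{PQ}(\hbar)\|\asymp e^{\nu^k_{PQ}(b)/\hbar}$.
\end{theorem}

\begin{proof}
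First let $P,Q$ not lie over branch points. By theorem \ref{th:transport}(1), two classes
$(a,m)$ and $(a,m')$ in $\cS$ differ by a cycle in the kernel of $\pi_*$ with zero real
period. So $m=m'$, and the classes in $\cS$ have distinct indices $a$. By proposition
\ref{prop:almost}(2), the sum in \eqref{eq:main} then has norm $\asymp e^{\nu/\hbar}$.

By \eqref{eq:gronwall}, the functions $\hbar\log\|\wedge^kT_{PQ}(\hbar)\|$ are Lipschitz in
$(P,Q)$, uniformly in $\hbar$. They converge on a dense set, and therefore everywhere. The
limit is determined by its values on that set.
\end{proof}

Thus the $k$-th singular value of $T_{PQ}$ has the exponent $\nu^k_{PQ}-\nu^{k-1}_{PQ}$,
where $\nu^0_{PQ}=0$. These numbers are the vector distance of the harmonic map to a
building constructed in \cite{KNPS1}. For non-resonant $b$ this distance depends neither on
the ultrafilter, nor on $\nabla_0$, nor on the point of $\cJ_b$.

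\section{The semiclassical asymptotic of the monodromy}\label{sec:traces}

A trace can be exponentially smaller than the norm of the monodromy matrix, so the next
theorem is not a consequence of theorem \ref{th:transport}.

\begin{theorem}\label{th:traces}
Let $f$ be a nonzero regular function on the character variety. There is a continuous
function $f^{\mathrm{trop}}\colon B^{sm}\to\RR$ with the following properties.
\begin{enumerate}
\item Near each point, $f^{\mathrm{trop}}$ is the maximum of finitely many real periods
$\re\oint_\Gamma\lambda$, where $\Gamma\in H_1(\Sigma_b,\ZZ)$.
\item For each $b$ there are a finite nonempty set $\cS\subset\ZZ^d$ of cycles with real
period $f^{\mathrm{trop}}(b)$ and constants $c_m\in\CC^*$ such that, for every
semiclassical family over $b$ and every $r\ge1$,
\[
    f(\rho_\hbar)=\sum_{m\in\cS}c_mX^m(\hbar)+O\big(\hbar^re^{f^{\mathrm{trop}}(b)/\hbar}\big).
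\]
The symbols are represented to any order at least $r$.
\item If $f^{\mathrm{trop}}$ is differentiable at $b$, then $\cS$ has one element, and
$\hbar\log|f|\to f^{\mathrm{trop}}(b)$ along every sequence in $\cM$ that has $\hbar>0$ and
converges to a point of $\cJ_b$.
\end{enumerate}
\end{theorem}

\begin{proof}
By fact (2) and \eqref{eq:gronwall}, $f$ is a holomorphic function on $\cD$ of at most
exponential growth. It does not vanish on any open set, because $\mathcal R$ is
irreducible. Expand it as in \eqref{eq:laurent}, and for $y\in V''$ put
\[
    \tau(y)=\max\{\langle m,y\rangle\mid c_m\ne0\}.
\]
One fixed term bounds $\tau(y)/|y|$ from below. By \eqref{eq:support}, only finitely many
$m$ can attain the maximum on $V''$. By proposition \ref{prop:laurent}, for large $M$,
\begin{equation}\label{eq:trace-expansion}
    f=\sum_{|m|\le M}c_mX^m+O\big(|y|^{-r}e^{\tau(y)}\big)
\end{equation}
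uniformly as $y\to\infty$ in $V''$. Parseval's identity now gives
$\max_\theta|f|\asymp e^{\tau(y)}$.

Let $b'$ be close to $b$. A sequence with $\hbar>0$ that converges to a point of $\cJ_{b'}$
has $\hbar y\to\re Z(b')$. Hence $\tau(\re Z(b'))$ is the largest value of
$\limsup\hbar\log|f|$ over all such sequences. This description involves no choices. So the
local functions $\tau\circ\re Z$ glue to a function $f^{\mathrm{trop}}$ that satisfies (1).

To prove (2), restrict \eqref{eq:trace-expansion} to the points \eqref{eq:strip} and keep
the terms with $\langle m,Y_0\rangle=\tau(Y_0)$. The other terms are exponentially smaller.
The independence of $r$ follows from Parseval's identity, as in theorem \ref{th:transport}.

If $\tau$ is differentiable at $Y_0$, the maximum there is attained by a single $m$. This
term dominates \eqref{eq:trace-expansion} on a cone around $Y_0$, which proves (3).
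\end{proof}

\begin{proposition}
Let $b$ be non-resonant and $\gamma\in\pi_1C$. Let $z_1,\dots,z_n$ be the eigenvalues of
$\rho_\hbar(\gamma)$, ordered by decreasing modulus. Then the limits of $\hbar\log|z_i|$
exist and are the same for all semiclassical families over $b$.
\end{proposition}

\begin{proof}
Apply theorem \ref{th:traces} to $f_k=\Tr\wedge^k\rho(\gamma)$. Twisting by unitary line
bundles, as in the proof of theorem \ref{th:transport}, shows that all cycles in $\cS$
project to $k[\gamma]$. Since $b$ is non-resonant, $\cS$ has one element. Hence
$\hbar\log|f_k|\to f_k^{\mathrm{trop}}(b)$. By the Newton polygon estimate,
$\log|z_1\cdots z_k|$ differs by a bounded amount from the value at $k$ of the least
concave majorant of $j\mapsto\log|f_j|$, $0\le j\le n$. The proposition follows.
\end{proof}

\appendix

\section{The proof of the lemma \ref{lem:correction}}\label{sec:appendix}

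We use the theorem of H\"ormander and Demailly \cite{Hor, Dem} in the following form. Let
$\Omega$ be a Stein manifold of dimension $d$ with a K\"ahler form $\omega$. Let
$\mathcal F$ be a Hermitian holomorphic vector bundle whose curvature is at least
$\omega\otimes\mathrm{id}$ in the sense of Nakano. Then for every smooth $\dbar$-closed
$\mathcal F$-valued $(d,1)$-form $g$ in $L^2$ there is a smooth $(d,0)$-form $v$ with
$\dbar v=g$ and $\|v\|_{L^2}\le\|g\|_{L^2}$.

By proposition \ref{prop:almost}(1), the complex structure of $\cD$ differs from the flat
one by $O(|y|^{-N})$, together with all derivatives. So for large $|y|$ the forms
$\partial w_j$ are a basis of $(1,0)$-forms, and
$\omega_1=i\sum_j\partial w_j\wedge\overline{\partial w_j}$ is comparable to the flat
metric. For a linear function $\ell(y)$, and for a convex function $u(y)$ with bounded
first and second derivatives, we get
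\begin{equation}\label{eq:convex}
    i\partial\dbar\ell=O(|y|^{-N}),\qquad
    i\partial\dbar u\ge-\mathrm{const}\cdot|y|^{-N}\omega_1 .
\end{equation}

\subsection{A Stein domain}

Choose independent linear forms $\ell_1,\dots,\ell_d$, positive at $Y_0$, such that the
closed cone $\{\ell_j\ge0\}$ lies in $V\cup\{0\}$. For large $R_1$ put
\[
    \Omega=\Big\{\ell_j(y)>0,\ \prod_j\ell_j(y)>R_1\Big\}\subset\cD,\qquad
    \varphi=-\sum_j\log\ell_j(y).
\]
The minimum of $|y|$ on $\Omega$ tends to infinity with $R_1$, and
$\ell_j\ge\mathrm{const}\cdot|y|^{1-d}$ on $\Omega$. We have
\[
    i\partial\dbar\varphi=\sum_j\ell_j^{-2}\,i\partial\ell_j\wedge\dbar\ell_j
        -\sum_j\ell_j^{-1}\,i\partial\dbar\ell_j .
\]
The first sum is at least $\mathrm{const}\cdot|y|^{-2}\omega_1$. By \eqref{eq:convex}, the
second is $O(|y|^{d-1-N})$. Since $N\ge d+2$, for large $R_1$ the form
$\omega=i\partial\dbar\varphi$ is K\"ahler and
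\begin{equation}\label{eq:omega}
    \omega\ge\mathrm{const}\cdot|y|^{-2}\omega_1
\end{equation}
with a positive constant independent of $R_1$. The function
\[
    \frac1{-\varphi-\log R_1}+\Big(\varphi+\sum_j\ell_j\Big)
\]
is an exhaustion of $\Omega$. Its first term is a convex increasing function of $\varphi$.
Its second term is strictly plurisubharmonic by \eqref{eq:convex} and \eqref{eq:omega}.
Hence $\Omega$ is Stein.

\subsection{The curvature}

Give the canonical bundle $K_\Omega$ the metric in which
$\partial w_1\wedge\dots\wedge\partial w_d$ has norm one. This frame is holomorphic up to
$O(|y|^{-N})$, together with derivatives. So the curvature of $K_\Omega$ is $O(|y|^{-N})$.

Give $\cH^*$ the metric in which the frame $\hat e^{\,a}=e^{\sigma_a}e^a$ is orthonormal. By
proposition \ref{prop:almost}(2), it is uniformly equivalent to the original one. By
proposition \ref{prop:almost}(3),
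\begin{equation}\label{eq:dual-frame}
    \dbar\hat e^{\,a}=\dbar\sigma_a\,\hat e^{\,a}-\sum_{a'}\beta_{a'a}\hat e^{\,a'} .
\end{equation}
The differentials $d\sigma_a$ are bounded. So the curvature of $\cH^*$ in this frame is
\[
    \operatorname{diag}\big(2i\partial\dbar\sigma_{a'}\big)+O(|y|^{3-N}).
\]

We may assume that $\langle y,Y_0\rangle>0$ on the closed cone $\{\ell_j\ge0\}$ minus the
origin. On the slice $\langle y,Y_0\rangle=1$ the function $q$ is a positive definite
quadratic form. So for large $\kappa$ all the functions $\kappa q+\sigma_{a'}-\sigma_a$ are
convex on this slice of the cone. They are homogeneous of degree one, so they are convex on
the whole cone.

Fix $a$. Let $\mathcal F=\cH^*\otimes K_\Omega^{-1}$, and multiply its squared norm by
$e^{-\Phi}$, where
\[
    \Phi=2r\varphi-2\sigma_a+2\kappa q .
\]
The curvature of $\mathcal F$ is
\[
    2r\,\omega\otimes\mathrm{id}
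        +\operatorname{diag}\big(2i\partial\dbar(\kappa q+\sigma_{a'}-\sigma_a)\big)
        +O(|y|^{3-N}).
\]
By \eqref{eq:convex} and \eqref{eq:omega}, it is at least $\omega\otimes\mathrm{id}$ when
$R_1$ is large.

\subsection{The estimate}

Regard $g=\dbar e^a$ as a closed $\mathcal F$-valued $(d,1)$-form. By
\eqref{eq:dual-frame}, its flat norm is $O(|y|^{3-N}e^{-\sigma_a})$. Measuring it with
$\omega$ costs at most a factor $|y|$, by \eqref{eq:omega}. Also
$e^{-2r\varphi}=O(|y|^{2rd})$. Therefore
\[
    \|g\|^2_{L^2}\le\mathrm{const}\int_\Omega|y|^{8-2N+2rd}\,dy\,d\theta .
\]
The integral converges because $N\ge(r+1)d+5$. We obtain a section $v$ of $\cH^*$ with
$\dbar v=\dbar e^a$ and
\begin{equation}\label{eq:L2}
    \int_\Omega\|v\|^2\,e^{2\sigma_a-2\kappa q}\prod_j\ell_j^{2r}\,dy\,d\theta<\infty .
\end{equation}

Let $V'$ be a cone whose closure lies in $\{\ell_j>0\}\cup\{0\}$. For large $y\in V'$ the
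unit ball $\mathsf B$ around a point $(y,\theta)$ lies in $\Omega$. On this ball
$\ell_j\asymp|y|$, and $\sigma_a$ and $q$ vary by bounded amounts. So \eqref{eq:L2} gives
\[
    \|v\|_{L^2(\mathsf B)}=O\big(|y|^{-r}e^{-\sigma_a(y)+\kappa q(y)}\big).
\]
In the frame $\hat e^{\,a'}$ and the coordinates $(y,\theta)$, the operator $\dbar$ is
uniformly elliptic on these balls, and its coefficients are bounded in $C^3$. The interior
estimate gives
\[
    \|v\|_{C^1(\frac12\mathsf B)}\le\mathrm{const}\cdot
        \big(\|v\|_{L^2(\mathsf B)}+\|g\|_{C^2(\mathsf B)}\big)
        =O\big(|y|^{-r}e^{-\sigma_a(y)+\kappa q(y)}\big).
\]
The section $\tilde e^{\,a}=e^a-v$ is holomorphic. This proves part (2).

For part (1), note that $g=\dbar w_j$ is a single-valued closed form of size $O(|y|^{-N})$.
Repeat the argument with $\mathcal F=K_\Omega^{-1}$ and $\Phi=2r\varphi$. It gives a function
$v_j$ with $\dbar v_j=\dbar w_j$ and $|v_j|+|dv_j|=O(|y|^{-r})$ on $\cD'$. This completes the
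proof of the lemma.

\end{document}
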